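\documentclass[letterpaper,12pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}

\newcommand{\Pw}{\mathcal{P}(\omega)}
\newcommand{\I}{\mathcal{I}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\Fin}{\mathrm{Fin}}
\newcommand{\cont}{\mathfrak{c}}
\newcommand{\sd}{\mathbin{\triangle}}

\title{Joint lists and rigidity of a Borel quotient\\ under the continuum hypothesis}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The question whether the continuum hypothesis yields a nontrivial automorphism of
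\(\Pw/\I\) for every Borel ideal \(\I\) is answered in the negative.
Using lists on \(\omega\) that resemble Habi\v{c}'s joint diamond sequences, I construct an
\(F_{\sigma\delta}\) ideal \(\I\) such that, provably in ZFC, an automorphism of
\(\Pw/\I\) is determined by countably many of its values. The quotient therefore has at
most continuum many automorphisms, and I show that each has a coanalytic graph.
If there is a Cohen real over \(L[a]\) for every real \(a\), then all of these
automorphisms are trivial. This hypothesis is consistent with GCH and \(\diamondsuit\), and
it follows from the existence of a measurable cardinal. Under CH no \(F_\sigma\) ideal has
these properties.
\end{abstract}

\section*{Introduction}

Quotients of \(\Pw\) by Borel ideals are simple to define, but their symmetries depend
heavily on the ambient set theory. Call a homomorphism between two such quotients
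\emph{trivial} if it has the form \([A]\mapsto[h^{-1}[A]]\) for some
\(h\colon\omega\to\omega\). There are at most \(\cont\) many of these.
Rudin~\cite{Rudin} showed that under CH the algebra \(\Pw/\Fin\) has \(2^\cont\)
automorphisms, while Shelah~\cite{Shelah} found a model in which all of its automorphisms
are trivial. The expectation that CH produces many automorphisms, and that forcing axioms
remove them, has guided the study of quotient structures ever since; see the
survey~\cite{Corona}.

The first half of this expectation is usually verified through saturation. Just and
Krawczyk~\cite{JustKrawczyk} proved that quotients by \(F_\sigma\) ideals are countably
saturated, and so under CH they are all isomorphic to \(\Pw/\Fin\). Farah~\cite{FarahCH}
and Farah and Shelah~\cite{FarahShelahCont} carried such back-and-forth arguments over to
many other ideals, using metric forms of saturation where the ordinary one fails. The
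general case has remained open. Does CH imply that \emph{every} quotient of \(\Pw\) by a
Borel ideal has a nontrivial automorphism, or even \(2^\cont\) of them? The problem is
recorded by Farah and Shelah in the introduction to~\cite{FarahShelah}, with a reference
to~\cite{FarahCH}.

The closest earlier results are of two kinds. Farah and Solecki~\cite{FarahSolecki} and
Oliver~\cite{Oliver} found Borel quotients that are nonisomorphic in ZFC. This limits what
CH can do, but gives no bound on the automorphisms of a single quotient. In the other
direction, Farah and Shelah~\cite{FarahShelah} used a measurable cardinal to force that all
isomorphisms between Borel quotients have continuous liftings. Of course CH fails in their
model.

We shall answer both forms of the question negatively. Theorem~\ref{thm:Few} gives, in ZFC,
an \(F_{\sigma\delta}\) ideal whose quotient has at most \(\cont\) automorphisms.
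Theorem~\ref{thm:Trivial} shows that all of them are trivial as long as there is a Cohen
real over each \(L[a]\), an assumption that is compatible with CH. We do not know whether
this assumption can be dropped.

Our construction has a parallel in Habi\v{c}'s work on guessing principles~\cite{Habic}. He calls a family
of diamond sequences \emph{joint} if arbitrary targets, one for each member, can all be
guessed on sets from a single filter. Our ideal will consist of the sets on which a fixed
family of guessing functions stops being joint. Inside any other set we can spend one of
the functions on building a subset that guesses itself, while the remaining functions stay
joint there. Such subsets turn out to be definable in the quotient from countably many
parameters.

Section~\ref{sec:Lists} introduces joint lists and the sets that guess themselves, and
section~\ref{sec:Ideal} defines the ideal. In section~\ref{sec:Recognizing} we count the
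automorphisms and compute their complexity. Section~\ref{sec:Lifting} contains a lifting
theorem, which we apply in section~\ref{sec:CH}.

Throughout, the ideals by which we form our quotients are proper and contain the finite
sets. We write \([A]\) for the class of \(A\), and we call a set \emph{positive} if it is
not in the ideal.

\section{Joint lists: a motivating example}
\label{sec:Lists}

Following~\cite{Habic}, a \emph{list} is a function \(d\) on \(\omega\) with
\(d(x)\subseteq x\) for all \(x\). Suppose that \(d\) takes each finite set as a value
infinitely often. We can then choose \(x_0<x_1<\dotsb\) with
\(d(x_n)=\{x_0,\dots,x_{n-1}\}\). The resulting set \(X\) satisfies \(d(x)=X\cap x\) at each
of its own points. In particular, \(X\) can be recovered if we know which of the countably
many sets
\[
\{x;\ t\text{ is an initial segment of }d(x)\}
\]
almost contain it. One might hope that an automorphism fixing these sets would have to fix
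\(X\). Coding the earlier terms of a sequence into the later ones is a familiar device; it
appears, for example, in the work of Maurey and Rosenthal~\cite{MaureyRosenthal} and of
Horowitz and Shelah~\cite{HorowitzShelah}.

There are two difficulties. First, the sets obtained from \(d\) form an almost disjoint
family, whereas we need a dense one. We cannot repeat the construction inside \(X\), since
\(d\) has no freedom left there. Second, if we pick \(x_n'\notin X\) with
\(d(x_n')=d(x_n)\), then the set of the \(x'_n\) carries the same description as \(X\). We
shall deal with both difficulties by having infinitely many lists that guess independently.

\begin{definition}
Let \(\langle d_j;j<\omega\rangle\) be a sequence of lists. A \emph{request} is a finite
partial function \(\sigma\) from \(\omega\) to \([\omega]^{<\omega}\). Its \emph{guessing
set} is
\[
S(\sigma)=\{x<\omega;\ d_j(x)=\sigma(j)\text{ for all }j\in\operatorname{dom}(\sigma)\}.
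\]
The sequence is \emph{joint} if \(S(\sigma)\) is infinite for every request \(\sigma\).
\end{definition}

Equivalently, for any finite targets \(t_j\) the sets \(\{x;d_j(x)=t_j\}\) lie in a common
proper filter extending the cofinite one. This is the notion of~\cite{Habic}, with the
finite intersection property in the role that the diagonal intersection property plays
there.

Joint sequences of lists exist. Enumerate the requests as
\(\langle\sigma_x;x<\omega\rangle\), repeating each infinitely often. Let
\(d_j(x)=\sigma_x(j)\) if this is defined and is a subset of \(x\), and let
\(d_j(x)=\emptyset\) otherwise. We fix this sequence for the rest of the paper.

For a reason that will appear in lemma~\ref{lemma:Dense}, our sets will be built several
points at a time.

\begin{definition}
Let \(X\subseteq\omega\) be infinite and \(j<\omega\). Divide \(X\) into consecutive
\emph{blocks} \(F_0<F_1<\dotsb\) of size \(j+1\). We say that \(X\) is a
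\emph{\(j\)-branch} if
\[
d_j(x)=F_0\cup\dots\cup F_{n-1}\qquad\text{for all \(n\) and all }x\in F_n.
\]
For a finite set \(t\), the \emph{cone} \(C_j(t)\) consists of those \(x\) for which \(t\)
is an initial segment of \(d_j(x)\). The \emph{cones of} a \(j\)-branch \(X\) are the sets
\(C_j(t)\), where \(t\) is a finite initial segment of \(X\).
\end{definition}

A \(j\)-branch is almost contained in each of its cones. Two distinct \(j\)-branches have
incomparable initial segments, and hence a pair of disjoint cones. In particular, they are
almost disjoint.

For finite \(W\subseteq\omega\) let \(\B_W\) be the family of sets that can be covered by a
finite set together with finitely many \(j\)-branches with \(j\in W\). Thus
\(\B_\emptyset=\Fin\). The condition that the definition imposes on a point \(x\in X\)
refers only to \(X\cap x\), so the \(j\)-branches are the infinite members of a closed set
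\(T_j\subseteq\Pw\). Let \(\K_{W,m}\) consist of those \(A\) for which \(A\setminus m\) is
covered by at most \(m\) members of \(\bigcup_{j\in W}T_j\). These families are compact,
are closed under subsets and increase with \(m\), and their union is \(\B_W\).

\begin{lemma}
\label{lemma:Thin}
If \(D\notin\B_W\) then there is an infinite \(Y\subseteq D\) such that
\begin{enumerate}
\item every cone either almost contains \(Y\) or is almost disjoint from it, and
\item \(|Y\cap X|\leq j+1\) for every \(j\in W\) and every \(j\)-branch \(X\).
\end{enumerate}
In particular, \(Y\) has finite intersection with every member of \(\B_W\).
\end{lemma}

\begin{proof}
Let \(\mathcal U\) be an ultrafilter containing \(D\) and no member of \(\B_W\). For each
\(j\in W\) at most one \(j\)-branch has all of its cones in \(\mathcal U\). Remove these
finitely many branches from \(D\). What remains is in \(\mathcal U\), so it has an infinite
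subset \(Y_0\) which is almost contained in every cone in \(\mathcal U\) and almost disjoint
from every other cone. Then \(Y_0\) satisfies (1) and has finite intersection with every
\(j\)-branch for \(j\in W\).

Colour a pair from \(Y_0\) by the set of those \(j\in W\) for which the two points lie in
different blocks of some \(j\)-branch. Let \(Y\subseteq Y_0\) be infinite and homogeneous.
Suppose that \(j\) belongs to its colour. Then, for \(x<x'\) in \(Y\), the set \(d_j(x')\)
is an initial segment of a \(j\)-branch, end-extends \(d_j(x)\) and contains \(x\). So
\(\bigcup_{x\in Y}d_j(x)\) is a \(j\)-branch containing \(Y\), which is impossible. The
colour of \(Y\) is therefore empty, and this gives (2).
\end{proof}

\section{The ideal of a joint sequence}
\label{sec:Ideal}

As a first attempt we might declare a set positive if some tail of the lists is joint on it.
This gives a relative of the nowhere dense ideal. To tell a branch from its imitations we
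add a second way of being positive. A set that spreads over infinitely many \(j\)-branches
may let a prescribed infinite family of lists guess nothing but \(\emptyset\). A single
\(j\)-branch will not have this option.

Fix a partition \(\langle N_j;j<\omega\rangle\) of \(\omega\) into infinite sets and write
\(N_W=\bigcup_{j\in W}N_j\).

\begin{definition}
A \emph{type} is a pair \(q=(W,k)\), where \(W\subseteq\omega\) is finite and \(k<\omega\).
A request \(\sigma\) is a \emph{\(q\)-request} if
\(\operatorname{dom}(\sigma)\cap k=\emptyset\) and \(\sigma(i)=\emptyset\) for all
\(i\in\operatorname{dom}(\sigma)\cap N_W\). A set \(A\subseteq\omega\) is
\emph{\(q\)-joint} if
\[
A\cap S(\sigma)\notin\B_W\qquad\text{for every \(q\)-request }\sigma.
\]
Let \(\I\) be the family of sets that are not \(q\)-joint for any type \(q\).
\end{definition}

From now on \(\I\) denotes this family, and positivity refers to it.

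\begin{lemma}
\label{lemma:Basic}
Let \(q=(W,k)\) and let \(A\) be \(q\)-joint.
\begin{enumerate}
\item If \(\sigma\) is a \(q\)-request and \(B\in\B_W\) then
\((A\cap S(\sigma))\setminus B\) is positive.
\item If \(A\setminus A'\in\I\) then \(A'\) is \(q\)-joint.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), take \(k'\geq k\) with \(\operatorname{dom}(\sigma)\subseteq k'\). If \(\tau\) is
a \((W,k')\)-request then \(\sigma\cup\tau\) is a \(q\)-request. The set in question is
thus \((W,k')\)-joint.

For (2), suppose that \(B=A'\cap S(\sigma)\) is in \(\B_W\) for some \(q\)-request
\(\sigma\). Then \(A\setminus A'\) includes \((A\cap S(\sigma))\setminus B\), and so it is
positive by (1).
\end{proof}

\begin{proposition}
The family \(\I\) is a proper \(F_{\sigma\delta}\) ideal containing the finite sets.
\end{proposition}

\begin{proof}
Clearly \(\I\) contains the finite sets and is closed under subsets. If \(A_0\cup A_1\) is
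\(q\)-joint and \(A_0\in\I\), then \(A_1\) is \(q\)-joint by lemma~\ref{lemma:Basic}(2), so
\(\I\) is closed under unions. It is proper since \(\omega\) is \((\emptyset,0)\)-joint.
Finally, each \(\B_W\) is \(F_\sigma\), so being \(q\)-joint is a \(G_\delta\) property,
and there are only countably many types.
\end{proof}

Quotients can be told apart by asking which decreasing sequences have nonzero lower bounds;
compare~\cite{FarahSolecki}. For our ideal there is a simple criterion.

\begin{lemma}
\label{lemma:LowerBounds}
Let \(A_0\supseteq A_1\supseteq\dotsb\). The classes \([A_n]\) have a nonzero lower bound in
\(\Pw/\I\) if and only if there is a single type \(q\) such that every \(A_n\) is
\(q\)-joint.
\end{lemma}

\begin{proof}
The forward direction is immediate from lemma~\ref{lemma:Basic}(2). For the converse let
\(q=(W,k)\) and enumerate the \(q\)-requests as \(\sigma_n\), each infinitely often. The set
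\(A_n\cap S(\sigma_n)\) is not in the closed family \(\K_{W,n}\), so it has a finite subset
\(F_n\notin\K_{W,n}\). The union \(A\) of the \(F_n\) is almost contained in each \(A_n\).
For every \(q\)-request \(\sigma\) the set \(A\cap S(\sigma)\) lies outside infinitely many
\(\K_{W,n}\), and hence outside \(\B_W\). So \(A\) is \(q\)-joint.
\end{proof}

The next lemma is the main use of jointness. One list guesses the set that we are building,
and the later lists simultaneously guess whatever is needed to keep that set positive.

\begin{lemma}
\label{lemma:Dense}
Every positive set includes a positive \(j\)-branch for some \(j\).
\end{lemma}

\begin{proof}
Let \(A\) be \((W,k)\)-joint. Choose \(j\notin N_W\) with \(j\geq k\) and
\(j\geq\sum_{i\in W}(i+1)\). Enumerate the \((W,j+1)\)-requests as \(\sigma_n\), each
infinitely often, and fix an enumeration of all cones.

We choose the blocks \(F_n\) recursively. Let \(t_n=F_0\cup\dots\cup F_{n-1}\). Since
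\(\sigma_n\cup\{(j,t_n)\}\) is a \((W,k)\)-request, the set
\[
D_n=\{x\in A\cap S(\sigma_n);\ d_j(x)=t_n\}
\]
is not in \(\B_W\). Let \(Y_n\subseteq D_n\) be given by lemma~\ref{lemma:Thin}. Take
\(F_n\) to consist of \(j+1\) points of \(Y_n\), so large that they lie above \(t_n\) and
that each of the first \(n\) cones either includes \(F_n\) or misses it. Then
\(X=\bigcup_nF_n\) is a \(j\)-branch and \(X\subseteq A\).

We claim that \(X\) is \((W,j+1)\)-joint. If not, there is a \((W,j+1)\)-request \(\sigma\)
such that \(X\cap S(\sigma)\) is almost covered by the members of finite families
\(\mathcal X_i\) of \(i\)-branches, for \(i\in W\). For any two distinct members of the same
\(\mathcal X_i\) there is a cone that almost contains one and is almost disjoint from the
other. Hence, for large \(n\), the block \(F_n\) meets at most one member of each
\(\mathcal X_i\). By the choice of \(Y_n\), it meets that member in at most \(i+1\) points.
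But if \(n\) is large and \(\sigma_n=\sigma\), then these branches cover \(F_n\). This gives
\(j+1\leq\sum_{i\in W}(i+1)\), contrary to the choice of \(j\).
\end{proof}

\section{Recognizing the branches in the quotient}
\label{sec:Recognizing}

We now describe each branch purely in terms of the order of \(\Pw/\I\) and countably many
parameters. These will be the cones and the sets \(Z_i=\{x;d_i(x)=\emptyset\}\).

\begin{definition}
An element \(b\in\Pw/\I\) is \emph{\(j\)-blank} if \(b\neq0\) and \(b\leq[Z_i]\) for all but
finitely many \(i\in N_j\).
\end{definition}

\begin{lemma}
\label{lemma:Blank}
Let \(A\) be positive and \(j<\omega\).
\begin{enumerate}
\item If \(A\) is included in a \(j\)-branch then \([A]\) is not \(j\)-blank.
\item If \(A\cap X\in\I\) for every \(j\)-branch \(X\) then there is a \(j\)-blank element
below \([A]\).
\end{enumerate}
\end{lemma}

\begin{proof}
Let \(A\) be \((W,k)\)-joint.

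(1) The empty request shows that \(A\notin\B_W\), so \(j\notin W\). For every \(i\in N_j\)
with \(i\geq k\), it follows that \(\sigma=\{(i,\{0\})\}\) is a \((W,k)\)-request. The set
\(A\cap S(\sigma)\) is disjoint from \(Z_i\), and it is positive by
lemma~\ref{lemma:Basic}(1). Thus \([A]\not\leq[Z_i]\).

(2) Let \(q=(W\cup\{j\},k)\). We first check that \(A\) is \(q\)-joint. Any \(q\)-request
\(\sigma\) is also a \((W,k)\)-request. If \(A\cap S(\sigma)\) were in
\(\B_{W\cup\{j\}}\), then, for some \(B\in\B_W\), finitely many \(j\)-branches would cover
\((A\cap S(\sigma))\setminus B\). This set would then be in \(\I\) by our assumption,
contradicting lemma~\ref{lemma:Basic}(1).

A \(q\)-request remains a \(q\)-request if we add to it finitely many pairs
\((i,\emptyset)\) with \(i\in N_j\) and \(i\geq k\). Therefore all of the sets
\[
A_n=A\cap\bigcap\{Z_i;\ i\in N_j\text{ and }k\leq i<n\}
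\]
are \(q\)-joint. By lemma~\ref{lemma:LowerBounds} their classes have a nonzero lower bound,
and this lower bound is \(j\)-blank.
\end{proof}

\begin{proposition}
\label{prop:Definable}
Let \(X\) be a \(j\)-branch and \(b\in\Pw/\I\). Then \(b\leq[X]\) if and only if
\begin{enumerate}
\item[(a)] \(b\leq[C]\) for every cone \(C\) of \(X\), and
\item[(b)] there is no \(j\)-blank element below \(b\).
\end{enumerate}
\end{proposition}

\begin{proof}
If \(b\leq[X]\) then (a) is clear and (b) follows from lemma~\ref{lemma:Blank}(1).
Conversely, suppose that \(b=[A]\) satisfies (a) and that \(A\setminus X\) is positive.
Every \(j\)-branch \(X'\neq X\) is almost disjoint from some cone of \(X\), so
\(A\cap X'\in\I\). Lemma~\ref{lemma:Blank}(2) now applies to \(A\setminus X\) and shows that
(b) fails.
\end{proof}

\begin{theorem}
\label{thm:Few}
Two automorphisms of \(\Pw/\I\) that agree on the countably many classes \([C_j(t)]\) and
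\([Z_i]\) are equal. In particular, \(\Pw/\I\) has at most \(\cont\) automorphisms.
\end{theorem}

\begin{proof}
It suffices to consider an automorphism \(\Phi\) that fixes all of these classes. Such a
\(\Phi\) preserves conditions (a) and (b) of proposition~\ref{prop:Definable}, so it fixes
the class of every branch. By lemma~\ref{lemma:Dense} every element of the quotient is the
supremum of the classes of branches below it. Hence \(\Phi\) is the identity. The bound
follows since \(\cont^{\aleph_0}=\cont\).
\end{proof}

So CH cannot give this quotient \(2^\cont\) automorphisms. The same description of the
branches also tells us how to compute an automorphism from its values on the parameters. By
the \emph{graph} of \(\Phi\) we mean the set of pairs \((A,B)\) with \(\Phi([A])=[B]\).

\begin{theorem}
\label{thm:Graph}
Every automorphism of \(\Pw/\I\) has a coanalytic graph. Every isomorphism from \(\Pw/\I\)
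onto the quotient by a Borel ideal has a projective graph.
\end{theorem}

\begin{proof}
Let \(\J\) be a Borel ideal and \(\Phi\colon\Pw/\I\to\Pw/\J\) an isomorphism. Choose
representatives \(C'_j(t)\) and \(Z_i'\) for the images of \([C_j(t)]\) and \([Z_i]\). Let
\(R(j,X,Y)\) say that \(X\) is a \(j\)-branch and \([Y]\leq\Phi([X])\). By
proposition~\ref{prop:Definable} this holds exactly when \(X\) is a \(j\)-branch and
\begin{enumerate}
\item[(a\('\))] \(Y\setminus C_j'(t)\in\J\) for every finite initial segment \(t\) of
\(X\), and
\item[(b\('\))] for every \(m\), the classes of the sets
\(Y\cap\bigcap\{Z_i';\ i\in N_j\text{ and }m\leq i<n\}\), for \(n<\omega\), have no nonzero
lower bound.
\end{enumerate}
Thus \(R\) is projective. If \(\J=\I\), then lemma~\ref{lemma:LowerBounds} shows that
(b\('\)) is a Borel condition on \(Y\), and so \(R\) is Borel.

We claim that
\begin{equation}
\label{eq:Meet}
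\Phi([A])\wedge[B]\neq0\iff
\exists j\ \exists X\subseteq A\ \exists Y\subseteq B\ \bigl(Y\notin\J\text{ and }R(j,X,Y)\bigr).
\end{equation}
The implication from right to left is clear. For the other one, lemma~\ref{lemma:Dense}
gives a positive branch \(X\subseteq A\) with \(\Phi([X])\leq[B]\), and we let
\(Y\subseteq B\) represent \(\Phi([X])\).

The right side of \eqref{eq:Meet} is projective, and it is analytic if \(\J=\I\). This
finishes the proof, because \(\Phi([A])=[B]\) holds just in case both
\(\Phi([A])\wedge[\omega\setminus B]\) and \(\Phi([\omega\setminus A])\wedge[B]\) are zero.
\end{proof}

As we recalled in the introduction, under CH the quotient by any \(F_\sigma\) ideal has
\(2^\cont\) automorphisms. The complexity of \(\I\) therefore cannot be lowered to
\(F_\sigma\). Our construction leaves the best studied class of \(F_{\sigma\delta}\) ideals
undecided.

\begin{question}[open]
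Is there an analytic P-ideal whose quotient has, in ZFC, at most \(\cont\) automorphisms?
\end{question}

\section{Lifting definable homomorphisms}
\label{sec:Lifting}

A \emph{lifting} of a homomorphism \(\Psi\colon\Pw\to\Pw/\I\) is a map
\(F\colon\Pw\to\Pw\) with \(\Psi(A)=[F(A)]\) for all \(A\). In this section we show that a
Baire measurable lifting can be replaced by one of the form \(A\mapsto h^{-1}[A]\). In the
terminology of~\cite{FarahAQ}, the ideal \(\I\) has the Radon--Nikodym property.

Results of this kind go back to Veli\v{c}kovi\'c~\cite{Velickovic} for \(\Fin\). They were
proved for wide classes of ideals by Farah~\cite{FarahAQ} and by Kanovei and
Reeken~\cite{KanoveiReeken}. Our plan is to work with one type at a time. A category
argument replaces \(\I\) by \(\B_W\) on a suitable guessing set. There we can average over
random sets, as Kanovei and Reeken do. We then confine the errors to a single small set and
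paste the results together.

For the next three lemmas fix a Boolean homomorphism \(\Psi\colon\Pw\to\Pw/\I\) that
vanishes on finite sets, a continuous lifting \(F\) of \(\Psi\), and a type \(q=(W,k)\).
Given a \(q\)-request \(\tau\), write \(D\equiv_\tau D'\) if
\((D\sd D')\cap S(\tau)\in\B_W\). This relation persists when \(\tau\) is extended.

\begin{lemma}
\label{lemma:Category}
There are a \(q\)-request \(\tau\) and a continuous lifting \(G\) of \(\Psi\) that preserves
all Boolean operations up to \(\equiv_\tau\).
\end{lemma}

\begin{proof}
We begin with an observation. Let \(e\) be a continuous map from a nonempty compact metric
space into \(\Pw\), with all values in \(\I\), and let \(\sigma\) be a \(q\)-request. Then
there is a \(q\)-request \(\tau\supseteq\sigma\) such that \(e(z)\equiv_\tau\emptyset\) for
all \(z\) in some nonempty open set. To see this, take \(k'\geq k\) with
\(\operatorname{dom}(\sigma)\subseteq k'\). No value of \(e\) is \((W,k')\)-joint, so the
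space is covered by the countably many closed sets
\(\{z;e(z)\cap S(\rho)\in\K_{W,m}\}\), where \(\rho\) is a \((W,k')\)-request and
\(m<\omega\). One of them has nonempty interior, and we let \(\tau=\sigma\cup\rho\).

Apply the observation first to the map sending \((A,B)\) to
\[
\bigl(F(A\cap B)\sd(F(A)\cap F(B))\bigr)\cup\bigl(F(A\cup B)\sd(F(A)\cup F(B))\bigr).
\]
We get a \(q\)-request \(\tau\), a number \(n_0\) and sets \(s,t\subseteq n_0\) such that
\(F\) preserves the intersection and the union of \(A\) and \(B\), up to \(\equiv_\tau\),
whenever \(A\cap n_0=s\) and \(B\cap n_0=t\).

Apply it next to the map \(A\mapsto\bigcup_{v\subseteq n_0}(F(v\cup A)\sd F(A))\) on
\(\mathcal P(\omega\setminus n_0)\). After extending \(\tau\), we get \(n\geq n_0\) and
\(u\subseteq n\setminus n_0\) such that \(F(v\cup u\cup A)\equiv_\tau F(u\cup A)\) for all
\(v\subseteq n_0\) and \(A\subseteq\omega\setminus n\).

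Now let \(G(A)=F(u\cup(A\setminus n))\). This is a continuous lifting of \(\Psi\). Taking
\(v\) to be \(s\), \(t\), \(s\cap t\) and \(s\cup t\), we see that \(G\) preserves all
binary intersections and unions up to \(\equiv_\tau\). A last application of the
observation, to a constant map, arranges that \(G(\emptyset)\equiv_\tau\emptyset\) and
\(G(\omega)\equiv_\tau\omega\). Then \(G\) preserves complements as well.
\end{proof}

Fix such \(\tau\) and \(G\), and write \(U=S(\tau)\). Probabilities below refer to the usual
product measure on \(\Pw\).

\begin{lemma}
\label{lemma:Averaging}
There is a partial function \(h\) from \(U\) to \(\omega\) such that, for every
\(A\subseteq\omega\), the set \(E(A)=(G(A)\cap U)\sd h^{-1}[A]\) is in \(\B_W\).
\end{lemma}

\begin{proof}
We shall use the following fact twice.
\begin{quote}
\((\ast)\) If \(D\) is a random subset of \(U\) that always belongs to \(\B_W\), and
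\(\varepsilon>0\), then \(\{y\in U;\Pr(y\in D)\geq\varepsilon\}\in\B_W\).
\end{quote}
Indeed, otherwise this set has an infinite subset \(Y\) as in lemma~\ref{lemma:Thin}. Since
\(D\cap Y\) is always finite, \(\Pr(y\in D)\) tends to \(0\) along \(Y\), a contradiction.

For \(y\in U\) define \(f_y\colon\Pw\to\mathbb F_2\) by letting \(f_y(A)=1\) if and only if
\(y\in G(A)\). By continuity \(f_y\) depends on finitely many coordinates. Let \(\delta(y)\)
be the probability, for independent random \(A,B,C\), that at least one of the equations
\begin{align}
f_y(A\sd C)&=f_y(A)+f_y(C),\label{eq:Add}\\
f_y((A\cap B)\sd C)&=f_y(A)f_y(B)+f_y(C)\label{eq:Mult}
\end{align}
fails. By lemma~\ref{lemma:Category} and \((\ast)\), the set
\(U_0=\{y\in U;\delta(y)\geq1/20\}\) is in \(\B_W\).

Fix \(y\in U\setminus U_0\). We apply the linearity test of Blum, Luby and
Rubinfeld~\cite{BLR}, with the Fourier analysis of~\cite{BCHKS}. For \(g=(-1)^{f_y}\),
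equation~\eqref{eq:Add} and Parseval's identity give
\[
1-2\delta(y)\leq\mathbb E\bigl[g(A)g(C)g(A\sd C)\bigr]
=\sum_s\hat g(s)^3\leq\max_s\hat g(s).
\]
So there is a finite set \(s_y\) such that \(f_y\) differs from the parity function
\(\ell_y(A)=|A\cap s_y|\bmod2\) with probability at most \(\delta(y)\). Each of the four
arguments in~\eqref{eq:Mult} is uniformly distributed, so \(\ell_y\) fails that equation
with probability at most \(5\delta(y)<1/4\). It fails precisely when the bilinear form
\[
\ell_y(A\cap B)+\ell_y(A)\ell_y(B)
=\sum_{\substack{a,b\in s_y\\a\neq b}}1_A(a)\,1_B(b)
\]
takes the value \(1\). A nonzero bilinear form over \(\mathbb F_2\) does so with probability
at least \(1/4\). Hence \(|s_y|\leq1\). Let \(h(y)=a\) if \(y\in U\setminus U_0\) and
\(s_y=\{a\}\), and leave \(h\) undefined elsewhere.

Now fix \(A\). If \(y\in E(A)\setminus U_0\) then \(f_y(A)\neq\ell_y(A)\). For random \(C\),
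the functions \(f_y\) and \(\ell_y\) agree at both \(C\) and \(A\sd C\) with probability at
least \(9/10\), and in that case \eqref{eq:Add} fails. By lemma~\ref{lemma:Category} and
\((\ast)\) we get \(E(A)\setminus U_0\in\B_W\), and so \(E(A)\in\B_W\).
\end{proof}

So far the branches that cover \(E(A)\) may depend on \(A\). Modulo \(\I\) they do not.

\begin{lemma}
\label{lemma:Confine}
There is a single \(B\in\B_W\) such that \(E(A)\setminus B\in\I\) for all
\(A\subseteq\omega\).
\end{lemma}

\begin{proof}
Suppose not. We recursively choose sets \(A_n\), positive sets \(P_n\subseteq E(A_n)\) and
finite families \(\mathcal X_n\) of branches from \(\B_W\). At stage \(n\) pick \(A_n\) such
that \(E(A_n)\) stays positive when the branches in the earlier families are removed from
it. Starting from this remainder, go through the \(j\in W\) in turn. If the current set has
positive intersection with some \(j\)-branch, replace it by that intersection and put the
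branch into \(\mathcal X_n\). Let \(P_n\) be the set obtained at the end.

Suppose that \(j\in W\) and that a \(j\)-branch \(X\) has positive intersection with
\(P_n\). Then some \(j\)-branch was chosen at stage \(n\). It includes \(P_n\), so it meets
\(X\) in an infinite set and must equal \(X\). Hence \(X\) misses all later \(P_m\). It
follows that a member of \(\B_W\) has positive intersection with only finitely many \(P_n\).

On the other hand, the map \(A\mapsto[E(A)]\) preserves symmetric differences, because \(G\)
lifts \(\Psi\). Therefore \(H_n=\{A;E(A)\cap P_n\in\I\}\) is a Borel subgroup of
\((\Pw,\sd)\). It omits \(A_n\), so its measure is at most \(1/2\). Consequently some \(A\)
lies outside infinitely many \(H_n\). This contradicts \(E(A)\in\B_W\).
\end{proof}

\begin{theorem}
\label{thm:Lifting}
Let \(\Psi\colon\Pw\to\Pw/\I\) be a Boolean homomorphism that vanishes on finite sets and
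has a Baire measurable lifting. Then there is an \(h\colon\omega\to\omega\) such that
\(\Psi(A)=[h^{-1}[A]]\) for all \(A\).
\end{theorem}

\begin{proof}
A homomorphism with a Baire measurable lifting has a continuous
one~\cite[lemma~1.3.2]{FarahAQ}; call it \(F\). For each type \(q=(W,k)\) the preceding
lemmas provide a \(q\)-request \(\tau_q\), a set \(B_q\in\B_W\) and a partial function
\(h_q\) such that, with \(M_q=S(\tau_q)\setminus B_q\),
\[
(F(A)\sd h_q^{-1}[A])\cap M_q\in\I\qquad\text{for all }A.
\]
Enumerate the types in order type \(\omega\). Let \(h\) be the partial function that agrees
with \(h_q\) on the part of \(M_q\) lying in no earlier \(M_{q'}\).

Given \(A\), let \(D=F(A)\sd h^{-1}[A]\). Each \(D\cap M_q\) is a finite union of sets in
\(\I\). If \(D\) were \(q\)-joint, then so would be \(D\setminus M_q\), by
lemma~\ref{lemma:Basic}(2). But \((D\setminus M_q)\cap S(\tau_q)\subseteq B_q\). Thus
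\(D\in\I\). Finally, the case \(A=\omega\) shows that \(h\) is defined outside a set in
\(\I\), so we may extend it arbitrarily to a total function.
\end{proof}

\section{Rigidity in models of the continuum hypothesis}
\label{sec:CH}

It remains to pass from a coanalytic graph to a Baire measurable lifting. We do so by
uniformization, as in~\cite{FarahShelah}. This is the only step at which we go beyond ZFC.

\begin{theorem}
\label{thm:Trivial}
Suppose that for every real \(a\) there is a Cohen real over \(L[a]\). Then every
automorphism of \(\Pw/\I\) is trivial. In fact, each is induced by a bijection between two
sets whose complements are in \(\I\).
\end{theorem}

\begin{proof}
Let \(\Phi\) be an automorphism. Its graph is coanalytic by theorem~\ref{thm:Graph}.
Kond\^o's theorem (see~\cite{Kechris}) says that a coanalytic relation can be uniformized by
a function with coanalytic graph. We thus get such a function \(F\), defined on all of
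\(\Pw\), with \(\Phi([A])=[F(A)]\). Preimages of clopen sets under \(F\) are
\(\mathbf\Delta^1_2\). Ihoda and Shelah~\cite{IhodaShelah} showed that our hypothesis is
equivalent to all \(\mathbf\Delta^1_2\) sets having the Baire property. So \(F\) is Baire
measurable, and theorem~\ref{thm:Lifting} gives an \(h\) with \(\Phi([A])=[h^{-1}[A]]\).

In the same way we get a function \(g\) for \(\Phi^{-1}\). Then \(f=g\circ h\) satisfies
\([f^{-1}[A]]=[A]\) for all \(A\), so \(A\in\I\) whenever \(f[A]\cap A=\emptyset\). The set
of points moved by any function is the union of three sets of this kind~\cite{Katetov}.
Hence \(g\circ h\), and likewise \(h\circ g\), is the identity outside a set in \(\I\). The
restriction of \(h\) to the fixed points of \(g\circ h\) is a bijection onto the fixed
points of \(h\circ g\), as required.
\end{proof}

\begin{corollary}
If ZFC is consistent, then so is ZFC \(+\) GCH \(+\) \(\diamondsuit\) together with the
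statement that all automorphisms of \(\Pw/\I\) are trivial. In particular, CH does not imply
that every quotient by a Borel ideal has a nontrivial automorphism.
\end{corollary}

\begin{proof}
Add \(\aleph_1\) Cohen reals to \(L\). This forcing is ccc and has size \(\aleph_1\), so it
preserves GCH and \(\diamondsuit\). Each real \(a\) of the extension depends on countably
many coordinates, and any other coordinate gives a Cohen real over \(L[a]\).
\end{proof}

In the presence of large cardinals no forcing is needed.

\begin{corollary}
If there is a measurable cardinal, then every automorphism of \(\Pw/\I\) is trivial. If
projective determinacy holds and \(\J\) is any Borel ideal, then every isomorphism from
\(\Pw/\J\) onto \(\Pw/\I\) is trivial.
\end{corollary}

\begin{proof}
If there is a measurable cardinal, then each \(L[a]\) has only countably many reals, and
theorem~\ref{thm:Trivial} applies. For the second statement, the isomorphism has a
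projective graph by theorem~\ref{thm:Graph}. Under projective determinacy, projective
relations have projective uniformizations and projective sets have the Baire property
(see~\cite{Kechris}). We can therefore apply theorem~\ref{thm:Lifting}.
\end{proof}

Theorems~\ref{thm:Few} and~\ref{thm:Graph} hold in every model of ZFC. In a model such as
\(L\), however, a function with coanalytic graph need not be Baire measurable, and our proof
of triviality does not apply.

\begin{question}[open]
Is every automorphism of \(\Pw/\I\) trivial in \(L\)?
\end{question}

\begin{thebibliography}{99}

\bibitem{BCHKS} M.~Bellare, D.~Coppersmith, J.~H\aa stad, M.~Kiwi, and M.~Sudan,
\emph{Linearity testing in characteristic two}, IEEE Trans. Inform. Theory \textbf{42} (1996).

\bibitem{BLR} M.~Blum, M.~Luby, and R.~Rubinfeld, \emph{Self-testing/correcting with
applications to numerical problems}, J. Comput. System Sci. \textbf{47} (1993).

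\bibitem{FarahAQ} I.~Farah, \emph{Analytic quotients: theory of liftings for quotients over
analytic ideals on the integers}, Mem. Amer. Math. Soc. \textbf{148} (2000), no.~702.

\bibitem{FarahCH} I.~Farah, \emph{How many Boolean algebras
\(\mathcal P(\mathbb N)/\mathcal I\) are there?}, Illinois J. Math. \textbf{46} (2002).

\bibitem{Corona} I.~Farah, S.~Ghasemi, A.~Vaccaro, and A.~Vignati, \emph{Corona rigidity},
Bull. Symb. Log. \textbf{31} (2025).

\bibitem{FarahShelah} I.~Farah and S.~Shelah, \emph{Trivial automorphisms}, Israel J. Math.
\textbf{201} (2014), arXiv:1112.3571.

\bibitem{FarahShelahCont} I.~Farah and S.~Shelah, \emph{Rigidity of continuous quotients},
J. Inst. Math. Jussieu \textbf{15} (2016).

\bibitem{FarahSolecki} I.~Farah and S.~Solecki, \emph{Two \(F_{\sigma\delta}\) ideals},
Proc. Amer. Math. Soc. \textbf{131} (2003).

\bibitem{Habic} M.~E. Habi\v{c}, \emph{Joint Laver diamonds and grounded forcing axioms},
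Ph.D. thesis, The City University of New York, 2017.

\bibitem{HorowitzShelah} H.~Horowitz and S.~Shelah, \emph{A Borel maximal eventually
different family}, Ann. Pure Appl. Logic \textbf{175} (2024).

\bibitem{IhodaShelah} J.~I. Ihoda and S.~Shelah, \emph{\(\Delta^1_2\)-sets of reals}, Ann.
Pure Appl. Logic \textbf{42} (1989).

\bibitem{JustKrawczyk} W.~Just and A.~Krawczyk, \emph{On certain Boolean algebras
\(\mathcal P(\omega)/I\)}, Trans. Amer. Math. Soc. \textbf{285} (1984).

\bibitem{KanoveiReeken} V.~Kanovei and M.~Reeken, \emph{New Radon--Nikodym ideals},
Mathematika \textbf{47} (2000).

\bibitem{Katetov} M.~Kat\v{e}tov, \emph{A theorem on mappings}, Comment. Math. Univ.
Carolinae \textbf{8} (1967).

\bibitem{Kechris} A.~S. Kechris, \emph{Classical descriptive set theory}, Graduate Texts in
Mathematics, vol.~156, Springer, 1995.

\bibitem{MaureyRosenthal} B.~Maurey and H.~P. Rosenthal, \emph{Normalized weakly null
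sequence with no unconditional subsequence}, Studia Math. \textbf{61} (1977).

\bibitem{Oliver} M.~R. Oliver, \emph{Continuum-many Boolean algebras of the form
\(\mathcal P(\omega)/\mathcal I\), \(\mathcal I\) Borel}, J. Symbolic Logic \textbf{69} (2004).

\bibitem{Rudin} W.~Rudin, \emph{Homogeneity problems in the theory of \v{C}ech
compactifications}, Duke Math. J. \textbf{23} (1956).

\bibitem{Shelah} S.~Shelah, \emph{Proper forcing}, Lecture Notes in Mathematics, vol.~940,
Springer, 1982.

\bibitem{Velickovic} B.~Veli\v{c}kovi\'c, \emph{Definable automorphisms of
\(\mathcal P(\omega)/\mathrm{fin}\)}, Proc. Amer. Math. Soc. \textbf{96} (1986).

\end{thebibliography}

\end{document}
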